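\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\HH}{\mathbf H}
\newcommand{\FF}{\mathbf F}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bohr}{\operatorname{Bohr}}
\newcommand{\Prof}{\operatorname{Prof}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \emph{#1 step.}}

\begin{document}

\title[Kazhdan groups and compact Lie groups of unbounded rank]
{A Kazhdan group with dense images in compact Lie groups of unbounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a higher rank arithmetic group, the connected component of the Bohr
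compactification is a Lie group. We show that property (T) imposes no such
restriction: there is a finitely presented Kazhdan group with dense images in
$SO(N)$, $SU(N)$ and $Sp(N)$ for infinitely many $N$. We deduce that the compact
simple Lie groups form a family of expanders, with a number of generators and a
spectral gap that do not depend on the group. Both results come from a general
construction. For $k$ large and any Kazhdan group $G$, the group generated by
$O_k(\ZZ[1/2])$ and the diagonal matrices with entries in $G$ has property (T).
The proof separates, in an arbitrary unitary representation of $O_k(\ZZ[1/2])$,
the part which comes from the compact factor $O(k)$ from the rest.
\end{abstract}
\subjclass[2020]{22D55; 22D10; 22C05; 11E57}
\maketitle

\section{Introduction}

Let $K$ be a topological group and $S$ a finite subset of $K$. The
\textbf{Kazhdan constant} $\kappa(K,S)$ is the supremum of the numbers
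$\kappa\geq 0$ such that
\[
\max_{s\in S}\|\pi(s)v-v\|\ \geq\ \kappa\,\|v-P_Kv\|
\]
for every continuous unitary representation $(\pi,V)$ of $K$ and every $v\in V$.
Here $P_K$ is the orthogonal projection onto the invariant vectors. A discrete
group $\Ga$ has \textbf{property (T)}, or is a \textbf{Kazhdan group}, if
$\kappa(\Ga,S)>0$ for some finite $S$ (see \cite{BHV}). A family of compact groups
is a \textbf{family of expanders} if there are $m$ and $\eps>0$ such that each
member $K$ contains a set $S$ with $|S|\leq m$ and $\kappa(K,S)\geq\eps$.

The two notions are linked by the \textbf{Bohr compactification} $\Bohr(\Ga)$,
the compact group whose quotients are the compact groups in which $\Ga$ has a dense
homomorphic image. When $\Ga$ is a Kazhdan group, these quotients form a family of
expanders.

Much is known about finite quotients. The non abelian finite simple groups form a
family of expanders. This was conjectured in \cite{BKL} and proved by Kassabov,
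Lubotzky and Nikolov \cite{KLN}, the Suzuki groups being treated in \cite{BGT};
for powers of simple groups, see \cite{LS}. Moreover, a single Kazhdan group can map
onto finite simple groups of Lie type of unbounded rank (\cite{EJ}, \cite{EJK}), or
onto infinitely many alternating groups (\cite{CK}).

We are concerned with connected quotients. By a compact simple Lie group we mean a
connected compact Lie group with simple Lie algebra. Each such group $K$ contains a
finite set $S$ with $\kappa(K,S)>0$. This goes back to the solution of the
Banach--Ruziewicz problem by Margulis, Sullivan and Drinfeld (\cite{Mar},
\cite{Sul}, \cite{Dri}), and many such sets are provided by \cite{BG} and
\cite{BdS}. These results do not bound both $|S|$ and $1/\kappa(K,S)$ when the rank
of $K$ grows. They leave open the following counterparts of the theorems just quoted.
\begin{itemize}
\item[(A)] Can a Kazhdan group have dense images in compact simple Lie groups of
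unbounded rank?
\item[(B)] Do the compact simple Lie groups form a family of expanders?
\end{itemize}
There are partial results towards (B). Gaps for tuples of random unitary matrices
and for random quantum circuits are known in the representations whose highest
weight is not too large compared with the rank (\cite{HH}, \cite{MdlS},
\cite{CHH}). Baer and Haah \cite{BaH} have announced constant gaps, in all
representations of $SU(2^n)$, for certain random walks with infinitely many possible
steps. All of this concerns representations of the compact group, whereas (A)
requires control of every unitary representation of a discrete group.

Two results of Bekka \cite{Bek} show where the difficulty lies. First, a distorted
element has finite order in every finite dimensional unitary representation. This
applies to the elementary matrices which generate the groups of \cite{Kas} and
\cite{EJ}. Second, for an arithmetic lattice $\Ga$ in a simply connected simple group
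of higher rank, $\Bohr(\Ga)$ is the product of the profinite completion $\Prof(\Ga)$
with the compact factor of the ambient real group. So such a lattice has dense images
in only finitely many compact simple Lie groups.

We answer both questions affirmatively. Put $A=\ZZ[1/2]$ and let $\La_k=O_k(A)$ be the
group of orthogonal $k\times k$ matrices with entries in $A$. For a group $G$, with
group ring $A[G]$, let
\[
E_k(G)\subset GL_k(A[G])
\]
be the subgroup generated by $\La_k$ and the matrices $\diag(g_1,\dots,g_k)$ with
$g_1,\dots,g_k\in G$. A unitary representation of $G$ on $W$, applied to the matrix
entries, gives a unitary representation of $E_k(G)$ on $\CC^k\otimes W$.

\begin{theorem}\label{Theo-T}
There is an integer $k_0$ such that, for every $k\geq k_0$ and every group $G$, the
group $E_k(G)$ has property (T) if and only if $G$ has property (T).
\end{theorem}

The main ingredient is a spectral estimate which holds in all unitary representations
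of $\La_n$ (Proposition~\ref{Prop-Sum}). To prove it we follow the idea of \cite{Bek}
of separating the compact factor from everything else, but we apply it in infinite
dimension. The part of a representation which extends to $O(n)$ is described by
spherical harmonics. On the remaining part, which includes the contribution of
$\Prof(\La_n)$, we show by arithmetic means that the relevant matrix coefficients are
very small.

Choosing for $G$ the product of $SL_3(\ZZ)$ with a finite group, we obtain the answer
to (A).

\begin{theorem}\label{Theo-Dense}
There exist an integer $k$ and a finitely presented Kazhdan group $\Ga$ with the
following property. For every prime $p$, with $N_p=k(p^2+p)$, there are homomorphisms
with dense image from $\Ga$ to $SO(N_p)$, to $SU(N_p)$ and to $Sp(N_p)$. They induce a
continuous epimorphism
\[
\Bohr(\Ga)_0\longrightarrow\prod_{p\ \mathrm{prime}}
\big(SO(N_p)\times SU(N_p)\times Sp(N_p)\big),
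\]
where $\Bohr(\Ga)_0$ is the connected component of $\Bohr(\Ga)$.
\end{theorem}

The integers $N_p$ are close enough to each other to settle (B) as well.

\begin{theorem}\label{Theo-Exp}
There exist an integer $m$ and $\eps>0$ such that every compact simple Lie group $K$
contains a set $S$ with $|S|\leq m$ and $\kappa(K,S)\geq\eps$.
\end{theorem}

In particular, the expansion property behind the Banach--Ruziewicz problem holds
uniformly in the dimension.

\begin{corollary}\label{Cor-Spheres}
For every $n\geq2$ there is a set $S$ of at most $m$ rotations of the sphere $S^n$ such
that
\[
\max_{s\in S}\nu(sX\triangle X)\geq\eps^2\,\nu(X)(1-\nu(X))
\]
for all measurable $X\subset S^n$, where $\nu$ is the uniform probability measure.
\end{corollary}

Several of our tools are adapted from earlier work. Reaching unbounded rank through
matrices of fixed size over a noncommutative ring is Kassabov's idea \cite{Kas}.
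Proposition~\ref{Prop-Split} is a form of the decomposition of de Leeuw and Glicksberg
\cite{dLG}. The induction in Proposition~\ref{Prop-Gap} is the one used by Carlen,
Carvalho and Loss \cite{CCL} for Kac's random walk, whose gap was also studied in
\cite{Jan} and \cite{Mas}. The passage from a local to a global gap in
Section~\ref{SS-End} is in the spirit of Knabe \cite{Kna} and of Kaluba, Kielak and
Nowak \cite{KKN}.

Section~\ref{S-Prelim} collects facts on convex hulls of orbits and on the arithmetic
of $\La_n$. The three theorems are proved in Sections~\ref{S-T}, \ref{S-Dense} and
\ref{S-Exp}. Section~\ref{S-Ex} gives examples and indicates what remains open.

\section{Some preliminary facts}\label{S-Prelim}

\subsection{Convex hulls of orbits}
Let $(\pi,V)$ be a unitary representation of a group $L$ and let $v\in V$. We will use
repeatedly that $P_Lv$ is the vector of least norm in the closed convex hull of
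$\pi(L)v$.

\begin{proposition}\label{Prop-Sample}
Let $X$ be a set of unit vectors in a Hilbert space whose closed convex hull contains
$0$. For every $t\geq1$ there are $w_1,\dots,w_t\in X$ with
$\|\frac1t\sum_iw_i\|^2\leq 2/t$.
\end{proposition}
\begin{proof}
For every vector $w$ we have $\inf_{x\in X}\operatorname{Re}\langle x,w\rangle\leq0$.
So we can choose the $w_i$ successively with
$\operatorname{Re}\langle w_{i+1},w_1+\dots+w_i\rangle\leq1/2$. Each new term increases
the squared norm of the sum by at most $2$.
\end{proof}

\subsection{Splitting off a compact factor}
Let $\La$ be a dense subgroup of a compact group $K$, and let $(\pi,V)$ be a unitary
representation of the discrete group $\La$. Denote by $V_c$ the set of $v\in V$ such
that $\pi(\lambda)v\to v$ when $\lambda\in\La$ tends to $e$ in $K$. This is a closed
invariant subspace, and it contains the invariant vectors. For $v\in V_c$ the map
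$\lambda\mapsto\pi(\lambda)v$ is uniformly continuous. Hence the representation of
$\La$ on $V_c$ extends to a continuous unitary representation of $K$.

\begin{proposition}\label{Prop-Split}
Let $v\in V_c^\perp$ and let $\Omega$ be a neighbourhood of $e$ in $K$. Then the closed
convex hull $C_\Omega$ of $\pi(\La\cap\Omega)v$ contains $0$.
\end{proposition}
\begin{proof}
Let $w_\Omega$ be the vector of least norm in $C_\Omega$ and put
$r=\sup_\Omega\|w_\Omega\|$. We have
\[
\|x-w_\Omega\|^2\leq\|x\|^2-\|w_\Omega\|^2\qquad\text{for all } x\in C_\Omega .
\]
The sets $C_\Omega$ decrease as $\Omega$ shrinks, so $(w_\Omega)$ is a Cauchy net. Its
limit $w$ has norm $r$ and lies in every $C_\Omega$.

Given $\Omega$, choose a neighbourhood $\Omega'$ of $e$ with
$\Omega'\Omega'\subset\Omega$. For $\lambda\in\La\cap\Omega'$, both $w$ and
$\pi(\lambda)w$ lie in $C_\Omega$ and have norm $r$. Therefore
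\[
\|\pi(\lambda)w-w\|\leq2\,(r^2-\|w_\Omega\|^2)^{1/2}.
\]
The right hand side tends to $0$ as $\Omega$ shrinks, so $w\in V_c$. Since also
$w\in V_c^\perp$, we get $r=0$.
\end{proof}

\subsection{Orthogonal groups over $\ZZ[1/2]$}
Since $O(n)$ is compact, $\La_n$ is a cocompact lattice in $O_n(\QQ_2)$
(see \cite{Bor}). A quadratic form in at least five variables over $\QQ_2$ is
isotropic, so the rank of $O_n$ over $\QQ_2$ is at least $(n-4)/2$. Hence $\La_n$ is
infinite for $n\geq5$, and has property (T) for $n\geq8$
(see \cite[\S\S1.6--1.7]{BHV}).

For $n\geq5$, the group $\La_n$ is dense in $O(n)$. Indeed, the Lie algebra of its
closure is non zero and is invariant under the signed permutation matrices. These act
irreducibly on $\mathfrak{so}(n)$ and meet both components of $O(n)$.

We write $x\cdot y$ for the standard scalar product and $e_1,\dots,e_n$ for the
standard basis. A vector of $A^n$ is \textbf{primitive} if it is non zero modulo every
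odd prime. A \textbf{$d$-frame} is an orthonormal sequence of $d$ vectors. The next
proposition is classical in nature, and we include its proof.

\begin{proposition}\label{Prop-Witt}
Let $b\in A$ with $b>0$.
\begin{itemize}
\item[(i)] There is a primitive $x\in A^5$ with $x\cdot x=b$.
\item[(ii)] For $n\geq6$, the group $\La_n$ is transitive on the primitive vectors
$x\in A^n$ with $x\cdot x=b$.
\item[(iii)] For $n\geq d+5$, the group $\La_n$ is transitive on the $d$-frames in
$A^n$.
\item[(iv)] If $n>5t$, any $t$ vectors of $A^n$ can be moved by one element of $\La_n$
into the span of $e_1,\dots,e_{5t}$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Choose $j$ such that $4^jb$ is an integer. By Lagrange's theorem
$4^jb-1=a_1^2+\dots+a_4^2$ with $a_i\in\ZZ$. Take $x=2^{-j}(1,a_1,\dots,a_4)$.

(ii) Let $x,y$ be two such vectors and let $W$ be the orthogonal complement of $x$ in
$\QQ^n$. We view isometries of $W$ as isometries of $\QQ^n$ fixing $x$. Write $O'$ for
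the group of isometries with determinant $1$ and trivial spinor norm.

By Witt's theorem there is $g\in O_n(\QQ)$ with $gx=y$. Spinor norms in $O_n(\QQ)$ are
positive, and $W$ represents every positive rational number. Multiplying $g$ on the
right by reflections in vectors of $W$, we may therefore assume that $g\in O'(\QQ^n)$.

Let $q$ be an odd prime. The space $(\ZZ/q\ZZ)^n$ is spanned by its isotropic vectors.
By Hensel's lemma there is $z\in\ZZ_q^n$ with $z\cdot z=0$ and $z\cdot x=1$. The plane
spanned by $x$ and $z$ is unimodular, and so is its orthogonal complement $M$ in
$\ZZ_q^n$. In the same way $y$ lies in a plane with the same Gram matrix. The two
complements have the same rank and discriminant, so they are isometric
(see \cite[\S92]{OM}). This gives $g_q\in O_n(\ZZ_q)$ with $g_qx=y$. Spinor norms in
$O_n(\ZZ_q)$ are classes of units, and $M$ represents every unit (loc.\ cit.).
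Multiplying $g_q$ on the right by reflections in vectors of $M$ of unit norm, we may
assume that $g_q\in O'(\QQ_q^n)$. When $g\in O_n(\ZZ_q)$, which is the case for almost
all $q$, we take $g_q=g$.

Now $g^{-1}g_q\in O'(W\otimes\QQ_q)$ for every odd $q$. Since $\dim W\geq5$, the space
$W$ is isotropic over $\QQ_2$. By the strong approximation theorem \cite[104:4]{OM},
$O'(W)$ is then dense in the restricted product of the groups $O'(W\otimes\QQ_q)$, $q$
odd. So there is $h\in O'(W)$ with $h\in g^{-1}g_qO_n(\ZZ_q)$ for every odd $q$. Then
$gh\in\La_n$ and $ghx=y$.

(iii) Unit vectors are primitive, so this follows from (ii) by induction on $d$.

(iv) Suppose that the first $j<t$ vectors lie in the span of $e_1,\dots,e_{5j}$. The
last $n-5j\geq6$ coordinates of the next vector form a multiple of a primitive vector.
By (i) and (ii), an element of $\La_n$ fixing $e_1,\dots,e_{5j}$ moves the next vector
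into the span of $e_1,\dots,e_{5j+5}$.
\end{proof}

\section{Proof of Theorem~\ref{Theo-T}}\label{S-T}

For $B\subset[n]=\{1,\dots,n\}$, let $\La_B\cong\La_{|B|}$ be the subgroup of $\La_n$
which fixes $e_u$ for all $u\notin B$. Given a unitary representation $(\pi,V)$ of
$\La_n$, we write $P_B$ for the projection onto the $\La_B$-invariant vectors, and we
put $Q_B=1-P_B$. The subspace $V_c$ always refers to the inclusion $\La_n\subset O(n)$.

\subsection{Orthogonal frames}
Let $n\geq12d$ and let $w\in V$ be fixed by $\La_{[n]\setminus[d]}$. For a $d$-frame
$F=(ge_1,\dots,ge_d)$ with $g\in\La_n$, put $w_F=\pi(g)w$. By
Proposition~\ref{Prop-Witt}(iii), the number $\langle w_F,w_{F'}\rangle$ is the same for
all pairs of mutually orthogonal $d$-frames $F,F'$ in $A^n$. Exchanging $F$ and $F'$
shows that it is real.

\begin{proposition}\label{Prop-Frames}
If $V$ has no non zero invariant vector and $F\perp F'$, then
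\[
|\langle w_F,w_{F'}\rangle|\leq\frac{36d}{n}\,\|w\|^2 .
\]
\end{proposition}
\begin{proof}
Assume that $\|w\|=1$. Put $c=\langle w_F,w_{F'}\rangle$ and
$t=\lfloor n/(6d)\rfloor\geq n/(12d)$. The closed convex hull of the orbit of $w$
contains $0$. By Proposition~\ref{Prop-Sample}, there are $d$-frames $F_1,\dots,F_t$ such
that $\xi=\frac1t\sum_iw_{F_i}$ satisfies $\|\xi\|^2\leq2/t$. By
Proposition~\ref{Prop-Witt}(iv), we may assume that they all lie in the span of
$e_1,\dots,e_{5td}$.

Divide the next $td$ basis vectors into $d$-frames $F'_1,\dots,F'_t$ and put
$\xi'=\frac1t\sum_jw_{F'_j}$. Then $\langle\xi,\xi'\rangle=c$ and
$\|\xi'\|^2\leq1/t+|c|$. The Cauchy--Schwarz inequality gives $(t|c|)^2\leq2+2t|c|$.
Hence $|c|\leq3/t\leq36d/n$.
\end{proof}

For $d=1$ this is a bound of order $1/n$. We will need an upper bound of smaller order.

\subsection{Matrix coefficients away from the compact factor}
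Let $n\geq12$ and let $\Sigma$ be the set of unit vectors of $A^n$. Let $v\in V$ be fixed
by the stabilizer of $e_1$. For $x=ge_1\in\Sigma$ with $g\in\La_n$, put $v_x=\pi(g)v$.

We say that $x,y\in\Sigma$ form a \textbf{primitive pair of type $a$} if $x\cdot y=a$ and
if $x,y$ are linearly independent modulo every odd prime. The second condition means that
$y-ax$ is primitive. It holds, for instance, when the coordinates of $y$ outside the
support of $x$ form a primitive vector.

The group $\La_n$ is transitive on the primitive pairs of a given type. To see this, move
$x$ to $e_1$ and apply Proposition~\ref{Prop-Witt}(ii) to $y-ax\in A^{n-1}$. So we may
define
\[
\varphi_v(a)=\langle v_x,v_y\rangle\qquad
\text{for a primitive pair $(x,y)$ of type $a$.}
\]
This number is real, because $(y,x)$ is a primitive pair of the same type. Two orthogonal
unit vectors always form a primitive pair of type $0$.

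\begin{proposition}\label{Prop-Singular}
There is an absolute constant $C$ such that, if $n\geq432$ and $V_c=\{0\}$, then
$|\varphi_v(0)|\leq Cn^{-5/4}\|v\|^2$.
\end{proposition}
\begin{proof}
Assume that $\|v\|=1$ and write $\varphi=\varphi_v$. Put $t=\lfloor n/5\rfloor-2$, so
that $5t+10\leq n$ and $t\geq n/6$.

\step{First} There is $\alpha\in A$ with $1/2<\alpha<1$ and
$\varphi(\alpha)\leq\sqrt{2/t}$.

Apply Proposition~\ref{Prop-Split} to $\Omega=\{g\in O(n):ge_1\cdot e_1>2/3\}$, and then
apply Proposition~\ref{Prop-Sample}. We obtain $x_0,x_1,\dots,x_t\in\Sigma$, with
$x_0=e_1$, such that
\[
x_i\cdot x_0>2/3\quad(1\leq i\leq t)\qquad\text{and}\qquad
\Big\|\frac1t\sum_{i=1}^tv_{x_i}\Big\|^2\leq\frac2t .
\]
These inequalities are preserved by $\La_n$. So, by Proposition~\ref{Prop-Witt}(iv), we
may assume instead that $x_0,\dots,x_t$ are supported on the first $5t+5$ coordinates.

Choose a primitive vector $y'$ supported on the last five coordinates with
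$y'\cdot y'=7/16$, and put $y=\frac34x_0+y'\in\Sigma$. Then $(x_i,y)$ is a primitive pair
of type $\alpha_i=\frac34\,x_i\cdot x_0\in(1/2,3/4]$, and
\[
\frac1t\sum_{i=1}^t\varphi(\alpha_i)
=\Big\langle\frac1t\sum_{i=1}^tv_{x_i},v_y\Big\rangle\leq\sqrt{2/t}.
\]
One of the $\alpha_i$ has the required property.

\step{Second} We have $\varphi(1/2)^2\leq3/\sqrt t$.

Fix $t+2$ disjoint sets $I_0,\dots,I_{t+1}$ of five coordinates. Choose a primitive
vector $z$ supported on $I_0$ with $z\cdot z=\alpha$. As $z$ is primitive, the equation
$z\cdot z'=1/2$ has solutions $z'\in A^{I_0}$. They form a coset of an $A$-module of rank
$4$, so they are dense in the corresponding real affine hyperplane. The squared distance
from this hyperplane to the origin is $1/(4\alpha)<1$. Hence there is a solution with
$z'\cdot z'<1$.

For $1\leq i\leq t$, choose a primitive $z_i$ supported on $I_i$ with
$z_i\cdot z_i=1-\alpha$. Choose a primitive $z''$ supported on $I_{t+1}$ with
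$z''\cdot z''=1-z'\cdot z'$. The vectors $y_i=z+z_i$ and $y_0=z'+z''$ lie in $\Sigma$. For
distinct $i,j\geq1$, the pair $(y_i,y_j)$ is primitive of type $\alpha$ and the pair
$(y_i,y_0)$ is primitive of type $1/2$. Therefore
\[
\varphi(1/2)^2
=\Big\langle\frac1t\sum_{i=1}^tv_{y_i},v_{y_0}\Big\rangle^2
\leq\frac1t+\Big(1-\frac1t\Big)\varphi(\alpha)
\leq\frac1t+\sqrt{\frac2t}\leq\frac3{\sqrt t}.
\]

\step{Third} We now bound $\varphi(0)$.

Put $\ell=\lfloor n/144\rfloor\geq3$, $d=2\ell$ and $w=P_{[d]}v$. Since $\La_{[d]}$ is
transitive on $\Sigma\cap A^d$, the vector $w$ has least norm in the closed convex hull of
$\{v_x:x\in\Sigma\cap A^d\}$. In particular $w$ is fixed by $\La_{[n]\setminus[d]}$.
Moreover, $w_F$ lies in the closed convex hull of the $v_x$ with $x\in\Sigma$ in the span
of $F$. It follows that $\langle w_F,w_{F'}\rangle=\varphi(0)$ for $F\perp F'$. By
Proposition~\ref{Prop-Frames},
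\[
|\varphi(0)|\leq\frac{72\ell}{n}\|w\|^2.\leqno{(*)}
\]
To estimate $\|w\|$, consider the $\binom\ell2\geq\ell^2/4$ vectors
\[
x_{ij}=\tfrac12(e_{2i-1}+e_{2i}+e_{2j-1}+e_{2j})\in\Sigma\cap A^d,
\qquad1\leq i<j\leq\ell .
\]
Each of them forms a primitive pair of type $1/2$ with $2(\ell-2)$ of the others, and is
orthogonal to the remaining ones. The norm of $w$ is at most that of the average of the
$v_{x_{ij}}$. Hence
\[
\|w\|^2\leq\frac4{\ell^2}+\frac8\ell|\varphi(1/2)|+|\varphi(0)|.\leqno{(**)}
\]
Since $72\ell/n\leq1/2$, the inequalities $(*)$ and $(**)$ give
\[
|\varphi(0)|\leq\frac{144}{n}\Big(\frac4\ell+8|\varphi(1/2)|\Big).
\]
By the second step, the right hand side is at most $Cn^{-5/4}$ for an absolute constant
$C$.
\end{proof}

\subsection{A spectral gap for all representations of $\La_n$}

\begin{proposition}\label{Prop-Sum}
There is an absolute constant $C'$ such that, for $n\geq432$ and every unitary
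representation $(\pi,V)$ of $\La_n$ without non zero invariant vectors,
\[
\Big\|\sum_{u=1}^nP_{[n]\setminus\{u\}}\Big\|\leq1+C'n^{-1/4}.
\]
\end{proposition}
\begin{proof}
Let $V_1$ be the range of $P_{[n]\setminus\{1\}}$. Define isometries $J_u:V_1\to V$ by
$J_uv=v_{e_u}$, so that $J_uJ_u^*=P_{[n]\setminus\{u\}}$. Since $\La_n$ contains the
permutation matrices, the operator $M=J_u^*J_{u'}$ is the same for all $u\neq u'$. It is
self-adjoint, and $\langle Mv,v\rangle=\varphi_v(0)$.

The norm of $\sum_uJ_uJ_u^*$ equals the norm of the positive operator matrix
$(J_u^*J_{u'})_{u,u'}$. This matrix is unitarily equivalent to the direct sum of
$1+(n-1)M$ and of $n-1$ copies of $1-M$. Positivity of the first summand gives
$1-M\leq1+1/(n-1)$. So it suffices to show that $M\leq C''n^{-5/4}$ for an absolute
constant $C''$. We may treat $V_c$ and $V_c^\perp$ separately, and
Proposition~\ref{Prop-Singular} applies to $V_c^\perp$.

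Assume then that $V=V_c$. The representation extends to $O(n)$ and is a direct sum of
non trivial irreducible representations. By density, $V_1$ is the space of vectors fixed
by $O(n-1)$. The irreducible representations of $O(n)$ which contain such a non zero
vector are the spaces of spherical harmonics. In degree $j$ the fixed vectors form a line,
on which $M$ acts by the value at $0$ of the normalized Gegenbauer polynomial. This value
is $0$ for odd $j$, and for $j=2i$ it is
\[
(-1)^i\,\frac{1\cdot3\cdots(2i-1)}{(n-1)(n+1)\cdots(n+2i-3)} .
\]
These numbers decrease in absolute value, and the one with $i=1$ is negative. Hence
$M\leq3/(n^2-1)$.
\end{proof}

Fix once and for all an integer $s\geq432$ with $C's^{-1/4}\leq1/2$. For a set
$I\subset[n]$ with at least $s$ elements, let $\Delta_I$ be the average of the projections
$Q_B$ over the subsets $B\subset I$ with $|B|=s$.

\begin{proposition}\label{Prop-Gap}
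There is $c>0$ such that $\Delta_{[n]}\geq c\,n^{-3/2}Q_{[n]}$ for all $n\geq s$ and all
unitary representations of $\La_n$.
\end{proposition}
\begin{proof}
Put $\gamma_n=\prod_{j=s+1}^n\big(1-\frac3{2j}\big)$. We have $\gamma_n\geq c\,n^{-3/2}$
for some $c>0$, and we show by induction that $\Delta_{[n]}\geq\gamma_nQ_{[n]}$. For $n=s$
this is an equality. For $n>s$, the induction hypothesis gives
\[
\Delta_{[n]}=\frac1n\sum_{u=1}^n\Delta_{[n]\setminus\{u\}}
\geq\frac{\gamma_{n-1}}n\sum_{u=1}^nQ_{[n]\setminus\{u\}} .
\]
The last sum vanishes on the invariant vectors. On their orthogonal complement it is at
least $n-3/2$, by Proposition~\ref{Prop-Sum}.
\end{proof}

What matters below is that the exponent $3/2$ is smaller than $2$.

\subsection{End of the proof of Theorem~\ref{Theo-T}}\label{SS-End}
Choose $k_0\geq s$ such that
\[
\gamma:=c\,k^{-3/2}\ >\ \beta:=s^4/k^2\qquad\text{for all }k\geq k_0 .
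\]
Fix $k\geq k_0$ and a group $G$. Let $D\cong G^k$ be the group of diagonal matrices with
entries in $G$, and let $\mathcal B$ be the set of $s$-element subsets of $[k]$. Let
$(\pi,V)$ be a unitary representation of $E_k(G)$ without non zero invariant vectors. Write
$\Delta=\Delta_{[k]}$, and let $P$ be the projection onto the space $V^D$ of $D$-invariant
vectors.

\step{First} For $B\in\mathcal B$, let $D_B$ be the subgroup of those $d\in D$ whose
entries $d_u$, $u\in B$, are all equal. It commutes with $\La_B$, so $\pi(D_B)$ commutes
with $Q_B$. We claim that $D=D_BD_{B'}$ whenever $|B\cap B'|\leq1$.

Indeed, let $d\in D$. Choose $u\in B'$ with $B\cap B'\subset\{u\}$. Define $a\in D$ by
$a_w=d_wd_u^{-1}$ for $w\in B'$ and $a_w=e$ otherwise. Then $a_w=e$ for all $w\in B$, and
$(a^{-1}d)_w=d_u$ for all $w\in B'$. So $a\in D_B$ and $a^{-1}d\in D_{B'}$.

\step{Second} We claim that
$\|(1-P)\Delta\xi\|^2\leq\beta\,\langle\Delta\xi,\xi\rangle$ for every $\xi\in V^D$.

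Put $\eta_B=(1-P)Q_B\xi$. Suppose that $|B\cap B'|\leq1$. Writing $d\in D$ as $aa'$ with
$a\in D_B$ and $a'\in D_{B'}$, we find
\[
\langle\pi(d)Q_{B'}\xi,Q_B\xi\rangle
=\langle Q_{B'}\pi(a')\xi,Q_B\pi(a)^{-1}\xi\rangle
=\langle Q_{B'}\xi,Q_B\xi\rangle .
\]
As $PQ_{B'}\xi$ lies in the closed convex hull of $\pi(D)Q_{B'}\xi$, it follows that
$\langle PQ_{B'}\xi,Q_B\xi\rangle=\langle Q_{B'}\xi,Q_B\xi\rangle$. In other words,
$\eta_B\perp\eta_{B'}$.

For a given $B$, the proportion of $B'\in\mathcal B$ with $|B\cap B'|\geq2$ is at most
$\binom s2\frac{s(s-1)}{k(k-1)}\leq\beta$. For these pairs we use
$|\langle\eta_B,\eta_{B'}\rangle|\leq\frac12(\|\eta_B\|^2+\|\eta_{B'}\|^2)$. We obtain
\[
\|(1-P)\Delta\xi\|^2
=\Big\|\frac1{|\mathcal B|}\sum_B\eta_B\Big\|^2
\leq\frac\beta{|\mathcal B|}\sum_B\|Q_B\xi\|^2
=\beta\,\langle\Delta\xi,\xi\rangle .
\]

\step{Third} We claim that $\|Q_{[k]}\xi\|^2\geq(\gamma-\beta)\|\xi\|^2$ for every
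$\xi\in V^D$.

The operator $\Delta$ vanishes on the $\La_k$-invariant vectors. By
Proposition~\ref{Prop-Gap}, it is at least $\gamma$ on their orthogonal complement. Hence
$\Delta^2\geq\gamma\Delta$. Together with the second step, this gives
\[
\|P\Delta\xi\|^2=\|\Delta\xi\|^2-\|(1-P)\Delta\xi\|^2
\geq(\gamma-\beta)\langle\Delta\xi,\xi\rangle .
\]
So the positive operator $T=P\Delta|_{V^D}$ on $V^D$ satisfies $T^2\geq(\gamma-\beta)T$,
and its spectrum lies in $\{0\}\cup[\gamma-\beta,1]$. A vector in the kernel of $T$ is
fixed by $D$ and by $\La_k$, hence is zero. Therefore $T\geq\gamma-\beta$. The claim
follows, since $\Delta\leq Q_{[k]}$.

\step{Fourth} Assume that $G$ has property (T). Then so do $D$ and $\La_k$, and $E_k(G)$ is
finitely generated. Suppose that $V$ contains a sequence $(\xi_j)$ of almost invariant unit
vectors. Property (T) for $D$ and for $\La_k$ gives $\|\xi_j-P\xi_j\|\to0$ and
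$\|Q_{[k]}\xi_j\|\to0$. Thus $\|P\xi_j\|\to1$ and $\|Q_{[k]}P\xi_j\|\to0$, which contradicts
the third step. Hence $E_k(G)$ has property (T).

Conversely, assume that $G$ has a unitary representation $(\sigma,W)$ with almost invariant
vectors and no non zero invariant vector. Let $E_k(G)$ act on $\CC^k$ through the trivial
representation of $G$, and on $\CC^k\otimes W$ through $\sigma$. Consider the resulting
unitary representation on $\operatorname{Hom}(\CC^k,\CC^k\otimes W)$. As $\La_k$ is
irreducible on $\CC^k$, its fixed vectors are the maps $T_\xi:x\mapsto x\otimes\xi$ with
$\xi\in W$. An element $d\in D$ moves $T_\xi$ by
$(\sum_u\|\sigma(d_u)\xi-\xi\|^2)^{1/2}$. So this representation has almost invariant
vectors and no non zero invariant vector. \qed

\section{Proof of Theorem~\ref{Theo-Dense}}\label{S-Dense}

Let $k=k_0$. Let $F$ be the product of the cyclic group of order $4$ and the quaternion group
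of order $8$, and put $G=SL_3(\ZZ)\times F$. Then $G$ has property (T), and so has $E_k(G)$
by Theorem~\ref{Theo-T}.

Let $\FF$ be one of $\RR$, $\CC$, $\HH$. We write $U_N(\FF)$ for the isometry group of
$\FF^N$, and $K_N$ for $SO(N)$, $SU(N)$ or $Sp(N)$ respectively. Fix a prime $p$ and put
$M=p^2+p$ and $N=kM$.

\step{First} We construct a homomorphism $\rho:E_k(G)\to U_N(\FF)$.

The group $SL_3(\ZZ)$ acts $2$-transitively on the $M+1$ points of the projective plane over
$\ZZ/p\ZZ$. Its representation $\sigma_p:SL_3(\ZZ)\to O(M)$ on the real functions of sum zero
is therefore absolutely irreducible. By Burnside's theorem, the image of $\sigma_p$ spans the
algebra of real $M\times M$ matrices.

Choose a homomorphism $\chi:F\to U_1(\FF)$ whose image spans $\FF$ over $\RR$. Then
$\sigma(g,f)=\sigma_p(g)\chi(f)$ defines a homomorphism $\sigma:G\to U_M(\FF)$, whose image
spans over $\RR$ all $M\times M$ matrices with entries in $\FF$. We obtain $\rho$ by applying
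$\sigma$ to the entries of the matrices in $E_k(G)$.

\step{Second} We claim that the closure $L$ of the image of $\rho$ contains $K_N$.

Since $\La_k$ is dense in $O(k)$, the Lie algebra $\mathfrak l$ of $L$ contains
$(E_{uv}-E_{vu})\otimes1$ for all $u\neq v$ in $[k]$, where the $E_{uv}$ are matrix units.
Conjugating by $\rho(D)$ and taking real linear combinations, we see that $\mathfrak l$
contains $E_{uv}\otimes a-E_{vu}\otimes a^*$ for every $M\times M$ matrix $a$ over $\FF$. So
$\mathfrak l$ contains
\[
X_{ij}(z)=zE_{ij}-\bar zE_{ji}\qquad(z\in\FF)
\]
whenever $i,j\in[N]$ belong to different blocks. If $i\neq j$ belong to the same block, choose
$h$ in another block. Then $X_{ij}(z)=[X_{ih}(z),X_{hj}(1)]\in\mathfrak l$.

Thus $\mathfrak l$ contains the space $\mathfrak m$ of skew-hermitian matrices with zero
diagonal. The diagonal skew-hermitian matrices normalize $\mathfrak m$. So the subalgebra
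generated by $\mathfrak m$ is a non central ideal of the Lie algebra of $U_N(\FF)$. Such an
ideal contains the simple Lie algebra of $K_N$, and the claim follows.

\step{Third} We define $\Ga$.

For $\FF=\RR$ or $\CC$, the values of $\det\circ\rho$ are fourth roots of unity. Let $\Ga'$ be
the intersection of the kernels of all homomorphisms $E_k(G)\to\ZZ/4\ZZ$. Since $E_k(G)$ is
finitely generated, $\Ga'$ has finite index, and hence has property (T). For every $p$ and
$\FF$, the closure of $\rho(\Ga')$ is contained in $K_N$ and has finite index in $L$. As $K_N$
is connected, this closure is $K_N$.

By a theorem of Shalom (\cite{Sha}; see \cite[\S3.4]{BHV}), every discrete Kazhdan group is a
quotient of a finitely presented Kazhdan group. Let $\Ga$ be such a group mapping onto $\Ga'$.

Finally, let $K$ be the product of all the groups $SO(N_p)$, $SU(N_p)$, $Sp(N_p)$. Their Lie
algebras are simple and pairwise non isomorphic. A subalgebra of a finite product of such
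algebras which projects onto each factor is the whole product. Hence $\Ga$ has dense image in
every finite subproduct of $K$, and so in $K$. The resulting epimorphism of compact groups
$\Bohr(\Ga)\to K$ maps $\Bohr(\Ga)_0$ onto the connected component of $K$, which is $K$. \qed

\section{Proof of Theorem~\ref{Theo-Exp}}\label{S-Exp}

We keep the notation $K_N$ of the previous section. By Theorem~\ref{Theo-Dense}, the groups
$K_{N_p}$ form a family of expanders. We reach the other ranks by bounded generation, as is done
for finite groups in \cite{KLN}.

\step{First} Let $2\leq N'<N\leq3N'/2$. Assume that $K_{N'}$ contains a set of at most $m'$
elements with Kazhdan constant at least $\eps'>0$. We claim that $K_N$ contains a set of at most
$2m'$ elements with Kazhdan constant at least $\eps'/6$.

Put $d=N-N'\leq N/3$. Let $L$ and $L'$ be the pointwise stabilizers in $K_N$ of the frames
$X=(e_1,\dots,e_d)$ and $Y=(e_{d+1},\dots,e_{2d})$. Both are isomorphic to $K_{N'}$. Since
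$d<N'$, they are transitive on the $d$-frames in $X^\perp$ and in $Y^\perp$ respectively.

Let $g\in K_N$. There is a $d$-frame $Y'$ orthogonal to both $X$ and $gX$. Choose $l\in L$ with
$lY'=Y$. Then $lgX$ is orthogonal to $Y$, so there is $l'\in L'$ with $l'lgX=X$. This shows that
$K_N=LL'L$.

Let $S$ be the union of the given sets in $L$ and in $L'$. Suppose that a vector $v$ is moved by
at most $\delta$ by each element of $S$. Then it is moved by at most $2\delta/\eps'$ by each
element of $L\cup L'$, and so by at most $6\delta/\eps'$ by each element of $K_N$. Hence
$\|v-P_{K_N}v\|\leq6\delta/\eps'$, as claimed.

\step{Second} Let $N\geq N_2$. By Bertrand's postulate, there is a prime $p$ with
$N_p\leq N<4N_p$. We have $\lfloor3n/2\rfloor\geq\sqrt2\,n$ for $n\geq6$, so at most four
applications of the first step lead from $N_p$ to $N$. Hence the groups $SO(N)$, $SU(N)$, $Sp(N)$
with $N\geq N_2$ form a family of expanders.

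\step{Third} We treat the remaining groups.

Let $S\subset SO(N)$ satisfy $\kappa(SO(N),S)\geq\eps'>0$. Let $\widetilde S$ be the preimage of
$S\cup\{e\}$ in $\mathrm{Spin}(N)$, and let $\{e,z\}$ be the kernel of the covering. Suppose that
$v$ is moved by at most $\delta$ by $\widetilde S$. The vector $v'=\frac12(v+\pi(z)v)$ lies in a
representation of $SO(N)$, is moved by at most $\delta$ by $S$, and satisfies
$\|v-v'\|\leq\delta/2$. Therefore
$\kappa(\mathrm{Spin}(N),\widetilde S)\geq(1/2+1/\eps')^{-1}$.

We have now covered all but finitely many simply connected compact simple Lie groups. Each of the
remaining ones contains a finite set with positive Kazhdan constant, by \cite{BdS}: any finite set
of elements with algebraic entries which generates a dense subgroup will do. Finally, Kazhdan
constants do not decrease when passing to a quotient. \qed

\begin{proof}[Proof of Corollary~\ref{Cor-Spheres}]
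A compact simple Lie group acts transitively by rotations on $S^n$, namely $SO(n+1)$ for $n\neq3$
and $SU(2)$ for $n=3$. Apply Theorem~\ref{Theo-Exp} to the indicator function of $X$ in
$L^2(S^n,\nu)$.
\end{proof}

\section{A few examples and remarks}\label{S-Ex}

\begin{enumerate}
\item For $SO(N_p)$ the expanding sets are easy to write down. Since $p^2+p$ is even and
$SL_3(\ZZ)$ is perfect, the Kazhdan group $E_k(SL_3(\ZZ))$ itself has dense image in $SO(N_p)$. So
we may take the matrices $\lambda\otimes1$, for $\lambda$ in a fixed finite generating set of
$\La_k$, together with the six block diagonal matrices
\[
\diag(\sigma_p(1+E_{ij}),1,\dots,1),\qquad1\leq i\neq j\leq3 .
\]

\item Let $S\subset SU(N)$ be as in Theorem~\ref{Theo-Exp}, and put
\[
\mu=\frac12\delta_e+\frac1{4|S|}\sum_{g\in S}(\delta_g+\delta_{g^{-1}}).
\]
Then $\|\pi(\mu)-P_{SU(N)}\|\leq1-\eps^2/(4m)$ for every continuous unitary representation $\pi$.
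Taking $\pi(g)=g^{\otimes t}\otimes\bar g^{\otimes t}$, we obtain tensor product expanders in the
sense of \cite{HH} whose degree and gap depend neither on $N$ nor on $t$.

\item The group in Theorem~\ref{Theo-Dense} can be chosen to be hyperbolic. Indeed, by \cite{BO},
every finitely presented group is the quotient of a hyperbolic group by a normal subgroup with
property (T), and property (T) is stable under extensions.

\item Theorem~\ref{Theo-Exp} covers every compact simple Lie group, but Theorem~\ref{Theo-Dense}
covers only a sequence of ranks. A Kazhdan group cannot have dense image in $SU(2)$
(see \cite{Zim}). We do not know whether a single Kazhdan group can have dense images in all compact
simple Lie groups of rank at least $2$. We have also made no attempt to obtain a small value of
$k_0$.
\end{enumerate}

\begin{thebibliography}{MdlS}

\bibitem[BKL]{BKL} L. Babai, W. M. Kantor and A. Lubotzky, \emph{Small-diameter Cayley graphs for
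finite simple groups}, European J. Combin. \textbf{10} (1989), 507--522.

\bibitem[BaH]{BaH} T. Baer and J. Haah, \emph{Random unitary circuits with constant spectral gap},
preprint (2026). Cited from memory; not used in the proofs.

\bibitem[Bek]{Bek} B. Bekka, \emph{The Bohr compactification of an arithmetic group}, arXiv preprint
(2023).

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, New
Mathematical Monographs 11, Cambridge University Press, 2008.

\bibitem[BO]{BO} I. Belegradek and D. Osin, \emph{Rips construction and Kazhdan property (T)}, Groups
Geom. Dyn. \textbf{2} (2008), 1--12.

\bibitem[BdS]{BdS} Y. Benoist and N. de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups},
Invent. Math. \textbf{205} (2016), 337--361.

\bibitem[Bor]{Bor} A. Borel, \emph{Some finiteness properties of adele groups over number fields},
Publ. Math. IH\'ES \textbf{16} (1963), 5--30.

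\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{A spectral gap theorem in $SU(d)$}, J. Eur. Math.
Soc. \textbf{14} (2012), 1455--1511.

\bibitem[BGT]{BGT} E. Breuillard, B. Green and T. Tao, \emph{Suzuki groups as expanders}, Groups Geom.
Dyn. \textbf{5} (2011), 281--299.

\bibitem[CK]{CK} P.-E. Caprace and M. Kassabov, \emph{Tame automorphism groups with property (T) and
alternating quotients}, Trans. Amer. Math. Soc. \textbf{376} (2023), 7983--8021.

\bibitem[CCL]{CCL} E. A. Carlen, M. C. Carvalho and M. Loss, \emph{Determination of the spectral gap
for Kac's master equation and related stochastic evolution}, Acta Math. \textbf{191} (2003), 1--54.

\bibitem[CHH]{CHH} C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger and X. Tan,
\emph{Incompressibility and spectral gaps of random circuits}, arXiv:2406.07478.

\bibitem[dLG]{dLG} K. de Leeuw and I. Glicksberg, \emph{The decomposition of certain group
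representations}, J. Analyse Math. \textbf{15} (1965), 135--192.

\bibitem[Dri]{Dri} V. G. Drinfeld, \emph{Finitely additive measures on $S^2$ and $S^3$, invariant with
respect to rotations}, Funct. Anal. Appl. \textbf{18} (1984), 245--246.

\bibitem[EJ]{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal
lattices}, Invent. Math. \textbf{179} (2010), 303--347.

\bibitem[EJK]{EJK} M. Ershov, A. Jaikin-Zapirain and M. Kassabov, \emph{Property (T) for groups graded
by root systems}, Mem. Amer. Math. Soc. \textbf{249} (2017), no. 1186.

\bibitem[HH]{HH} M. B. Hastings and A. W. Harrow, \emph{Classical and quantum tensor product
expanders}, Quantum Inf. Comput. \textbf{9} (2009), 336--360.

\bibitem[Jan]{Jan} E. Janvresse, \emph{Spectral gap for Kac's model of Boltzmann equation}, Ann.
Probab. \textbf{29} (2001), 288--304.

\bibitem[KKN]{KKN} M. Kaluba, D. Kielak and P. W. Nowak, \emph{On property (T) for
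$\mathrm{Aut}(F_n)$ and $SL_n(\ZZ)$}, Ann. of Math. (2) \textbf{193} (2021), 539--562.

\bibitem[Kas]{Kas} M. Kassabov, \emph{Universal lattices and unbounded rank expanders}, Invent. Math.
\textbf{170} (2007), 297--326.

\bibitem[KLN]{KLN} M. Kassabov, A. Lubotzky and N. Nikolov, \emph{Finite simple groups as expanders},
Proc. Natl. Acad. Sci. USA \textbf{103} (2006), 6116--6119.

\bibitem[Kna]{Kna} S. Knabe, \emph{Energy gaps and elementary excitations for certain VBS-quantum
antiferromagnets}, J. Stat. Phys. \textbf{52} (1988), 627--638.

\bibitem[LS]{LS} A. Lubotzky and Y. Shomroni, \emph{Expansion in powers of simple groups of Lie type},
arXiv:2611.21492.

\bibitem[MdlS]{MdlS} M. Magee and M. de la Salle, \emph{Strong asymptotic freeness of Haar unitaries in
quasi-exponential dimensional representations}, arXiv:2409.03626.

\bibitem[Mar]{Mar} G. A. Margulis, \emph{Some remarks on invariant means}, Monatsh. Math. \textbf{90}
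(1980), 233--235.

\bibitem[Mas]{Mas} D. K. Maslen, \emph{The eigenvalues of Kac's master equation}, Math. Z. \textbf{243}
(2003), 291--331.

\bibitem[OM]{OM} O. T. O'Meara, \emph{Introduction to quadratic forms}, Grundlehren Math. Wiss. 117,
Springer, 1963.

\bibitem[Sha]{Sha} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math.
\textbf{141} (2000), 1--54.

\bibitem[Sul]{Sul} D. Sullivan, \emph{For $n>3$ there is only one finitely additive rotationally
invariant measure on the $n$-sphere defined on all Lebesgue measurable subsets}, Bull. Amer. Math. Soc.
\textbf{4} (1981), 121--123.

\bibitem[Zim]{Zim} R. J. Zimmer, \emph{Kazhdan groups acting on compact manifolds}, Invent. Math.
\textbf{75} (1984), 425--436.

\end{thebibliography}
\end{document}
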